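\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Scattering for the energy-critical Zakharov system]{Scattering Theory for the Energy-Critical Zakharov System below the Ground State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Zakharov system in dimension four, where it is energy-critical. We prove that every solution in $H^1\times L^2$ whose energy and wave mass lie below those of the ground state scatters. No symmetry is assumed. This settles the scattering conjecture for this system, which was known for radial data. Concentration compactness reduces the problem to ruling out a soliton-like solution, and the difficulty is that no Galilean or Lorentz transformation brings such a solution to rest. We bound its speed instead. The no-waste Duhamel formula, applied to the wave component in both time directions, shows that the solution emits no sound, whereas a supersonic mass emits Cherenkov radiation. The remaining speeds are excluded by a virial estimate in a moving frame, which is valid up to and including the ground state energy.
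\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the Zakharov system
\begin{equation}\label{zak2}
iu_t+\Delta u=nu,\qquad n_{tt}-\Delta n=\Delta|u|^2,\qquad (t,x)\in\R\times\R^4,
\end{equation}
in which $u$ is complex-valued and $n$ is real-valued. With $V=n-i|\nabla|^{-1}n_t$, it takes the first order form
\begin{equation}\label{zak}
\begin{cases}
iu_t+\Delta u=(\re V)u,\\
iV_t+|\nabla|V=-|\nabla||u|^2,\\
(u,V)(0)=(u_0,V_0)\in\cH:=H^1(\R^4)\times L^2(\R^4).
\end{cases}
\end{equation}
The flow conserves the mass
\[
M(u)=\int_{\R^4}|u|^2\,dx
\]
and the energy
\[
E(u,V)=\int_{\R^4}\Big(\frac12|\nabla u|^2+\frac14|V|^2+\frac12(\re V)|u|^2\Big)dx,
\]
and $\cH$ is called the energy space.

The system has no scaling symmetry, because the map
\[
(u,V)\mapsto\big(\lambda u(\lambda^2t,\lambda x),\ \lambda^2V(\lambda^2t,\lambda x)\big)
\]
multiplies the speed of sound, here equal to $1$, by $\lambda$. In dimension four this map preserves each term of the energy, and in this sense \eqref{zak} is energy-critical. The ground state is the static solution $(W,-W^2)$, where
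\[
W(x)=\big(1+|x|^2/8\big)^{-1},\qquad -\Delta W=W^3 .
\]
We put $\kappa:=\|W^2\|_{L^2}$. Then $\|\nabla W\|_{L^2}=\kappa$ and $E(W,-W^2)=\kappa^2/4$.

Zakharov \cite{Zak} introduced \eqref{zak2} as a model for Langmuir waves in a plasma. For the local theory we refer to Bourgain and Colliander \cite{BC} and Ginibre, Tsutsumi and Velo \cite{GTV}, and for blowup results of virial type to Merle \cite{Merle}. In dimension three, Guo, Nakanishi and Wang \cite{GNW} described the radial dynamics below the ground state. In dimension four, Bejenaru, Guo, Herr and Nakanishi \cite{BGHN} proved scattering for small data. Guo and Nakanishi \cite{GN} then showed that radial solutions with $E<\kappa^2/4$ scatter if $\|V_0\|_{L^2}<\kappa$, and blow up in a weak sense if $\|V_0\|_{L^2}>\kappa$.

For large data without symmetry, Candy, Herr and Nakanishi determined the sharp range of local well-posedness \cite{CHN1} and proved global well-posedness below the ground state \cite{CHN2}. Candy \cite{Candy} proved that a failure of scattering in this region produces a solution whose orbit is precompact modulo translations. To our knowledge, the conjecture that all these solutions scatter has remained open.

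When the speed of sound tends to infinity, \eqref{zak2} formally becomes the focusing energy-critical nonlinear Schr\"odinger equation (NLS). For that equation, scattering below the ground state is due to Kenig and Merle \cite{KM} for radial data. For general data it is due to Killip and Visan \cite{KV} in dimensions $d\ge5$, Dodson \cite{Dod} for $d=4$, and Su and Zhao \cite{SZ} for $d=3$. The non-radial arguments exploit the Galilean structure of NLS. In its simplest form, a boost puts a minimal counterexample of finite mass at rest, after which a localized virial identity applies; see also \cite{DHR}. Without this structure the motion of the counterexample is a serious obstacle, as one sees for the focusing fourth-order NLS \cite{PS,IKN}. The Zakharov system is neither Galilean nor Lorentz invariant.

In this paper we prove the conjecture. We follow the scheme that Miao and Zheng \cite{MZ} used for the defocusing fourth-order NLS, which builds on \cite{CKSTT,TVZ,KV}. There, the no-waste Duhamel formula is used in both time directions to obtain low-frequency information that compactness alone does not give, and this information makes a Morawetz estimate applicable. We apply the first step to the wave component of \eqref{zak}. Its outcome is a speed limit, which takes the place of the negative regularity in \cite{MZ}.

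We first fix the terminology.

\begin{definition}[Solution]\label{def:sol}
A pair $(u,V)\in C(I;\cH)$ is a solution to \eqref{zak} on an interval $I$ if, on every compact interval $J\subset I$, it is the limit in $C(J;\cH)$ of classical solutions belonging to $C(J;H^{10}\times H^9)$. It is global if $I=\R$.
\end{definition}

These are the solutions constructed in \cite{CHN1}; see Proposition \ref{prop:lwp}.

\begin{definition}[Scattering]
A global solution scatters if there exist $(u_\pm,V_\pm)\in\cH$ such that
\begin{equation}\label{scat}
\big\|u(t)-e^{it\Delta}u_\pm\big\|_{H^1}+\big\|V(t)-e^{it|\nabla|}V_\pm\big\|_{L^2}\to0\qquad\text{as }t\to\pm\infty .
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(u_0,V_0)\in H^1(\R^4)\times L^2(\R^4)$ satisfy
\begin{equation}\label{below}
E(u_0,V_0)<\tfrac14\|W^2\|_{L^2}^2,\qquad \|V_0\|_{L^2}\le\|W^2\|_{L^2}.
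\end{equation}
Then the solution to \eqref{zak} is global and scatters in the sense of \eqref{scat}.
\end{theorem}

\begin{remark}
$(i)$ The second condition in \eqref{below} cannot be dropped, by the radial blowup result in \cite{GN}.

$(ii)$ Global existence is the theorem of \cite{CHN2}, and we take the reduction to a soliton-like solution from \cite{Candy}. What is new here is the exclusion of that solution, Theorem \ref{thm:rigid} below. Its proof is independent of \cite{CHN2,Candy}.

$(iii)$ The dimension enters our argument through the integrability of the decay rate $|t|^{-3/2}$ of free waves, and through the Sobolev embedding $\dot H^1\subset L^4$ with its sharp constant.
\end{remark}

\subsection{The outline of the proof of Theorem \ref{thm:main}}

We argue by contradiction. A failure of the theorem leads to a solution of the following kind.

\begin{definition}\label{def:ap}
A global solution $(u,V)$ to \eqref{zak} is almost periodic modulo translations, or soliton-like, if there is a function $x(\cdot):\R\to\R^4$ such that
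\begin{equation}\label{orbit}
\big\{(u,V)(t,\cdot+x(t)):\ t\in\R\big\}
\end{equation}
is precompact in $\cH$. We call $x(t)$ the spatial center, and we write $\cK$ for the closure of \eqref{orbit}.
\end{definition}

\begin{theorem}[Reduction to a soliton-like solution, \cite{CHN2,Candy}]\label{thm:candy}
Every solution to \eqref{zak} with data satisfying \eqref{below} is global. If one of them does not scatter, then there is a global solution with energy less than $\kappa^2/4$ which does not scatter and is almost periodic modulo translations.
\end{theorem}

The zero solution scatters. Hence Theorem \ref{thm:main} follows from the next result, which needs no assumption on the wave mass and includes the threshold energy.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $(u,V)$ be a global solution to \eqref{zak} which is almost periodic modulo translations. If $E(u,V)\le\kappa^2/4$, then $(u,V)\equiv(0,0)$.
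\end{theorem}

The first tool is a Duhamel formula without a free term. Let
\[
\cZ:=\big\{h\in\mathcal S(\R^4):\ \hat h\in C_c^\infty(\R^4\setminus\{0\})\big\}.
\]

\begin{lemma}[No-waste Duhamel formula]\label{lem:nowaste}
Let $(u,V)$ be a global solution which is almost periodic modulo translations. For all $t\in\R$ and $g\in\cZ$,
\begin{equation}\label{nowaste}
\begin{split}
\langle V(t),g\rangle&=i\int_{-\infty}^t\big\langle|u(s)|^2,\ e^{i(s-t)|\nabla|}|\nabla|g\big\rangle\,ds\\
&=-i\int_t^{\infty}\big\langle|u(s)|^2,\ e^{i(s-t)|\nabla|}|\nabla|g\big\rangle\,ds ,
\end{split}
\end{equation}
and both integrals converge absolutely.
\end{lemma}

Equating the two integrals shows that the density $|u|^2$ is orthogonal in spacetime to free waves. This identity is invariant under the scaling of the wave equation. At very large scales $|u|^2$ looks like a point mass, whose weight $M(u)$ is conserved and positive. A point mass in uniform supersonic motion is not orthogonal to free waves, because it resonates with them along the Cherenkov cone. This gives the following bound.

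\begin{theorem}[Subsonic motion]\label{thm:speed}
Let $(u,V)$ be a global solution to \eqref{zak} which is almost periodic modulo translations, with $u\not\equiv0$. Then
\begin{equation}\label{cstar}
c_*:=\limsup_{|t-s|\to\infty}\frac{|x(t)-x(s)|}{|t-s|}\le1 .
\end{equation}
\end{theorem}

No restriction on the energy is needed here. The underlying mechanism is familiar for classical particles coupled to a wave field; see Komech, Spohn and Kunze \cite{KSK} and Fr\"ohlich and Gang \cite{FG}.

The second tool is the virial functional of \cite{GN}, which goes back to \cite{Merle,GNW}. We carry it along a line with velocity $v$ that follows the spatial center for a long time. The motion creates terms from the momenta of both components. The Schr\"odinger momentum is removed by completing a square. The wave momentum cannot be removed, but Lemma \ref{lem:var} shows that it does not change the sign of the derivative as long as $|v|\le1$. Together with Theorem \ref{thm:speed}, this proves Theorem \ref{thm:rigid}.

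\medskip
Section 2 collects the local theory, the variational estimates and some facts about the spatial center. In Section 3 we prove Theorem \ref{thm:rigid}, taking Lemma \ref{lem:nowaste} and Theorem \ref{thm:speed} for granted. These two statements are proved in Section 4. The Appendix verifies the local conservation laws.

\subsection{Notations}

We write $\|\cdot\|_r$ for the norm of $L^r(\R^4)$, $\langle f,g\rangle=\int f\bar g\,dx$, and
\[
\hat f(\xi)=(2\pi)^{-2}\int_{\R^4}e^{-ix\cdot\xi}f(x)\,dx .
\]
The operator $|\nabla|$ has symbol $|\xi|$. Repeated indices $k,l$ in tensor expressions are summed from $1$ to $4$. The notation $X\lesssim Y$ means $X\le CY$. The constant $C$ may depend on the compact set $\cK$, but not on times, radii or velocities.

To a pair $(u,V)\in\cH$ we attach the real-valued quantities
\[
\rho=|u|^2,\qquad j=\im(\bar u\nabla u),\qquad n=\re V,\qquad \varphi=-|\nabla|^{-1}\im V,\qquad w=\nabla\varphi .
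\]
By Plancherel's theorem and Sobolev embedding,
\begin{equation}\label{phi}
\|V\|_2^2=\|n\|_2^2+\|w\|_2^2,\qquad\|\varphi\|_4\lesssim\|w\|_2 .
\end{equation}
To measure tails we use the density
\[
e:=|u|^2+|\nabla u|^2+|u|^4+|V|^2+|w|^2 .
\]

\section{Preliminaries}

\subsection{Dispersive estimate and local theory}

The class $\cZ$ is dense in $L^2$. It is invariant under translations, dilations, $|\nabla|^{\pm1}$ and $e^{it|\nabla|}$. We use the standard decay estimate for the wave equation in $\R^4$; see for instance \cite{Brenner}.

\begin{lemma}[Dispersive estimate]
For every $h\in\cZ$ there is a constant $C_h$ such that
\begin{equation}\label{disp}
\big\|e^{it|\nabla|}h\big\|_\infty\le C_h(1+|t|)^{-3/2},\qquad t\in\R .
\end{equation}
\end{lemma}

It is proved in \cite{CHN1} that \eqref{zak} is locally well-posed in $H^s\times H^{s-1}$ for all $s\ge1$, with continuous dependence on the data and persistence of higher regularity. Approximating the data by smooth functions, we obtain the following statement.

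\begin{proposition}[Local well-posedness, \cite{CHN1}]\label{prop:lwp}
Every $(u_0,V_0)\in\cH$ gives rise to a unique maximal-lifespan solution in the sense of Definition \ref{def:sol}. On compact subintervals of the lifespan it depends continuously on the data. Its mass and energy are constant.
\end{proposition}

The following identities are checked in the Appendix.

\begin{lemma}[Local conservation laws]\label{lem:laws}
Every solution satisfies, in the sense of distributions,
\begin{align}
\pa_t\rho&=-2\dv j,\label{mass}\\
\pa_t(j_k+nw_k)&=-\pa_lS_{kl}+\tfrac12\pa_k\Delta\rho,\label{mom}\\
\pa_t(n\varphi)&=-\dv(\varphi w)+|w|^2-n^2-n\rho,\label{equi}
\end{align}
where
\[
S_{kl}=2\re(\pa_k\bar u\,\pa_lu)+w_kw_l+\delta_{kl}\Big(\frac12n^2-\frac12|w|^2+n\rho\Big).
\]
\end{lemma}

\subsection{Variational estimates}

The sharp Sobolev inequality \cite{Aubin,Talenti} reads
\begin{equation}\label{sob}
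\kappa\|f\|_4^2\le\|\nabla f\|_2^2,\qquad f\in\dot H^1(\R^4).
\end{equation}
Equality holds only for multiples of translates and dilates of $W$. Since $W\notin L^2(\R^4)$, the inequality is strict for every nonzero $f\in H^1(\R^4)$. We also recall the diamagnetic inequality
\begin{equation}\label{dia}
\big\|\nabla|u|\big\|_2\le\|\nabla u-i\zeta u\|_2,\qquad\zeta\in\R^4 .
\end{equation}

For $v\in\R^4$ and $\sigma\in\{-1,+1\}$, define
\begin{equation}\label{K}
\begin{split}
K^\sigma_v(u,V):=\int_{\R^4}\Big(&2|\nabla u|^2+(\sigma-1)\,v\cdot j-\frac\sigma2|v|^2\rho\\
&+\frac12n^2+\frac12|w|^2-n\,v\cdot w+\frac52n\rho\Big)dx .
\end{split}
\end{equation}
The first three terms of the integrand add up to $2|\nabla u-\frac i2vu|^2$ if $\sigma=-1$, and to $2|\nabla u|^2-\frac12|v|^2\rho$ if $\sigma=+1$.

\begin{lemma}[Sign of the moving virial]\label{lem:var}
Let $(u,V)\in\cH$ with $u\ne0$ and $E(u,V)\le\kappa^2/4$. Put $a=\|n\|_2/\kappa$. Then $a\ne1$, and for every $|v|\le1$,
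\begin{align}
K^{-1}_v(u,V)&\ge\tfrac12(1-a)\big\|\nabla|u|\big\|_2^2&&\text{if }a<1,\label{Kminus}\\
K^{+1}_v(u,V)&\le-\tfrac12(a-1)\kappa^2&&\text{if }a>1.\label{Kplus}
\end{align}
\end{lemma}

\begin{proof}
Set
\[
b=\frac{\|w\|_2}{\kappa},\qquad T=\frac{\|\nabla|u|\|_2^2}{\kappa^2},\qquad X=-\frac1{\kappa^2}\int n\rho\,dx .
\]
By Cauchy--Schwarz and \eqref{sob} applied to $|u|$, we have $X\le aT$, with strict inequality if $a>0$. By \eqref{phi} and \eqref{dia}, the assumption on the energy gives
\begin{equation}\label{en}
2T+a^2+b^2-2X\le1 .
\end{equation}
If $a=1$, then $X<T$, which contradicts \eqref{en}. Hence $a\neq1$. Note also that $|v|\le1$ implies
\begin{equation}\label{wavemom}
\Big|\int n\,v\cdot w\,dx\Big|\le\kappa^2ab .
\end{equation}

\smallskip
{\bf Case 1: $a<1$.} From \eqref{dia}, \eqref{wavemom} and $X\le aT$, we get
\begin{equation}\label{c1}
2\kappa^{-2}K^{-1}_v\ge4T+(a-b)^2-5X\ge(4-5a)T+(a-b)^2 .
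\end{equation}
We claim that
\begin{equation}\label{c2}
(a-b)^2\ge\frac{4a^2-2}{1+a}\,T .
\end{equation}
This is clear if $2a^2\le1$. Otherwise we use the algebraic identity
\[
(1-a^2)(a-b)^2=(2a^2-1)(1-a^2-b^2)+(1-a^2-ab)^2 .
\]
By \eqref{en} and $X\le aT$, we have $1-a^2-b^2\ge2(1-a)T$. Inserting this and dividing by $1-a^2$ gives \eqref{c2}. Now \eqref{c1} and \eqref{c2} yield
\[
2\kappa^{-2}K^{-1}_v\ge\frac{(1-a)(2+a)}{1+a}\,T\ge(1-a)T,
\]
which is \eqref{Kminus}.

\smallskip
{\bf Case 2: $a>1$.} We rewrite \eqref{K} as
\[
K^{+1}_v=4E-\frac12|v|^2M-\frac12\|V\|_2^2-\int n\,v\cdot w\,dx+\frac12\int n\rho\,dx .
\]
Thus \eqref{wavemom} gives
\[
2\kappa^{-2}K^{+1}_v\le2-(a-b)^2-X .
\]
Since $T\ge X/a$, inequality \eqref{en} implies
\[
X\ge\mu(a^2+b^2-1),\qquad\mu:=\frac a{2(a-1)} .
\]
Minimizing over $b$, and using $a^3-3a+2=(a-1)^2(a+2)\ge0$, we find
\[
(a-b)^2+\mu b^2\ge\frac{\mu a^2}{1+\mu}=\frac{a^3}{3a-2}\ge1 .
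\]
Moreover $\mu(a^2-1)=a(a+1)/2\ge a$. Therefore $2\kappa^{-2}K^{+1}_v\le1-a$, which is \eqref{Kplus}.
\end{proof}

\begin{remark}
The restriction $|v|\le1$ is necessary for \eqref{Kminus}. Let $|v|>1$, let $n$ be small with frequencies concentrated near the line $\R v$, and choose $w$ close to $nv/|v|$. If $u$ is much smaller than $n$, then $K_v^{-1}$ is close to $(1-|v|)\|n\|_2^2<0$.
\end{remark}

\subsection{The spatial center}

Let $(u,V)$ be almost periodic modulo translations. The map $V\mapsto w$ is bounded on $L^2$ and commutes with translations, and $H^1\subset L^4$. Hence the compactness of $\cK$ implies that $\sup_t\int e(t,x)\,dx<\infty$, and that for every $\eta>0$ there is $C(\eta)<\infty$ with
\begin{equation}\label{tight}
\int_{|x-x(t)|\ge C(\eta)}e(t,x)\,dx\le\eta\qquad\text{for all }t\in\R .
\end{equation}

\begin{lemma}\label{lem:lip}
If $u\not\equiv0$, then $x(\cdot)$ differs by a bounded function from a Lipschitz function.
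\end{lemma}

\begin{proof}
Let $M=M(u)>0$ and $R_0=C(M/4)$. Fix $s,t\in\R$ and suppose that $D:=|x(t)-x(s)|-2R_0$ is positive. The function
\[
\psi(x)=\min\big\{(|x-x(s)|-R_0)_+,\,D\big\}
\]
is $1$-Lipschitz. It vanishes on $B(x(s),R_0)$ and equals $D$ on $B(x(t),R_0)$. By \eqref{tight} and \eqref{mass},
\[
\frac34DM-\frac14DM\le\int\psi\,\big(\rho(t)-\rho(s)\big)dx\le2|t-s|\sup_{\tau}\|j(\tau)\|_1\lesssim|t-s| .
\]
So $|x(t)-x(s)|\lesssim1+|t-s|$ for all $s,t$. The piecewise linear function that agrees with $x(\cdot)$ at the integers has the required properties.
\end{proof}

Adding a bounded function to $x(\cdot)$ affects neither the precompactness of \eqref{orbit} nor the number $c_*$ in \eqref{cstar}. From now on, whenever $u\not\equiv0$, we therefore take $x(\cdot)$ to be Lipschitz. In particular $c_*<\infty$.

We do not know that $x(\cdot)$ has an asymptotic velocity. The next lemma is a substitute: it finds long stretches on which the motion is nearly uniform and has the maximal speed.

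\begin{lemma}[Straight stretches]\label{lem:line}
Let $x:\R\to\R^4$ be Lipschitz, and let $c_*$ be the upper limit in \eqref{cstar}. There exist $v\in\R^4$ with $|v|=c_*$, times $t_m\in\R$ and scales $R_m\to\infty$ such that
\begin{equation}\label{line}
X_m(s):=\frac{x(t_m+R_ms)-x(t_m)}{R_m}\longrightarrow sv\qquad\text{as }m\to\infty,
\end{equation}
locally uniformly in $s\in\R$.
\end{lemma}

\begin{proof}
Choose $\tau_m\in\R$ and $\ell_m\to\infty$ with $|x(\tau_m+\ell_m)-x(\tau_m)|/\ell_m\to c_*$. By the Arzel\`a--Ascoli theorem, a subsequence of
\[
Y_m(s):=\frac{x(\tau_m+\ell_ms)-x(\tau_m)}{\ell_m}
\]
converges uniformly on $[0,1]$ to a function $Y$ with $Y(0)=0$. The definition of $c_*$ shows that $Y$ is $c_*$-Lipschitz, and $v:=Y(1)$ has length $c_*$. For $0\le s\le1$ we thus have $|Y(s)|\le s|v|$ and $|v-Y(s)|\le(1-s)|v|$. These two inequalities force $Y(s)=sv$.

Now put
\[
\delta_m=\sup_{0\le s\le1}|Y_m(s)-sv|,\qquad\epsilon_m=(\delta_m+\ell_m^{-1})^{1/2},
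\]
and let $t_m=\tau_m+\ell_m/2$ and $R_m=\epsilon_m\ell_m$. Then $\epsilon_m\to0$ and $R_m\ge\ell_m^{1/2}\to\infty$. For $|s|\le1/(2\epsilon_m)$ we have
\[
X_m(s)=\epsilon_m^{-1}\big(Y_m(\tfrac12+\epsilon_ms)-Y_m(\tfrac12)\big),
\]
and therefore $|X_m(s)-sv|\le2\delta_m/\epsilon_m\le2\epsilon_m$.
\end{proof}

\section{Extinction of the soliton-like solution}

In this section we prove Theorem \ref{thm:rigid}, assuming Lemma \ref{lem:nowaste} and Theorem \ref{thm:speed}. Throughout, $(u,V)$ is almost periodic modulo translations.

\subsection{The virial estimate in a moving frame}

Fix $\chi\in C_c^\infty(\R^4)$ with $\chi=1$ on $\{|x|\le1\}$. Given $t_0\in\R$, $x_0\in\R^4$, $|v|\le1$, $R\ge1$ and $\sigma\in\{-1,+1\}$, we write
\[
y=x-x_0-(t-t_0)v,\qquad\chi_R=\chi(y/R),\qquad B=y\,\chi(y/R),
\]
and we define
\begin{equation}\label{virial}
\cV(t):=\int_{\R^4}\Big[B\cdot\Big(j+\frac\sigma2\rho v+nw\Big)+\frac32\chi_R\,n\varphi\Big]dx .
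\end{equation}

\begin{lemma}\label{lem:virial}
The function $\cV$ is of class $C^1$ and satisfies
\begin{equation}\label{Vbound}
|\cV(t)|\lesssim R
\end{equation}
and
\begin{equation}\label{Vder}
\big|\cV'(t)-K_v^\sigma(u(t),V(t))\big|\lesssim\Big(\int_{|y|\ge R}e(t,x)\,dx\Big)^{1/2}.
\end{equation}
The constants do not depend on $t,t_0,x_0,v$ or $R$.
\end{lemma}

\begin{proof}
We have $\|B\|_\infty+\|\chi_R\|_4\lesssim R$. So \eqref{Vbound} follows from H\"older's inequality and \eqref{phi}.

Since $\pa_tB=-(v\cdot\nabla)B$ and $\pa_t\chi_R=-v\cdot\nabla\chi_R$, Lemma \ref{lem:laws} gives
\begin{align}
\cV'={}&\int\pa_lB_k\Big[S_{kl}-v_l(j_k+nw_k)+\frac\sigma2v_k(2j_l-v_l\rho)\Big]dx\label{d1}\\
&+\frac32\int\chi_R\big(|w|^2-n^2-n\rho\big)dx\label{d2}\\
&-\frac12\int\rho\,\Delta\dv B\,dx+\frac32\int\varphi\,\nabla\chi_R\cdot(w-nv)\,dx .\label{d3}
\end{align}
The right-hand side is continuous in $t$.

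On $\{|y|\le R\}$ we have $\pa_lB_k=\delta_{kl}$ and $\chi_R=1$. Moreover
\[
S_{kk}=2|\nabla u|^2+2n^2-|w|^2+4n\rho,
\]
so that
\[
S_{kk}+\frac32\big(|w|^2-n^2-n\rho\big)=2|\nabla u|^2+\frac12n^2+\frac12|w|^2+\frac52n\rho .
\]
On this region the integrands of \eqref{d1} and \eqref{d2} therefore add up to the integrand of \eqref{K}. On $\{|y|\ge R\}$, each of these three integrands is $O(e)$, because $\nabla B$ and $\chi_R$ are bounded uniformly in $R$.

The integrands in \eqref{d3} are supported in $\{|y|\ge R\}$. The first one is $O(R^{-2}\rho)$, and hence $O(e)$. For the second one we use
\[
\|\varphi\nabla\chi_R\|_2\le\|\varphi\|_4\|\nabla\chi_R\|_4\lesssim\|w\|_2\lesssim1
\]
and Cauchy--Schwarz. As $\int e\,dx\lesssim1$, all the errors are bounded by the right-hand side of \eqref{Vder}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:rigid}}

Assume that $E(u,V)\le\kappa^2/4$. If $u\equiv0$, then \eqref{nowaste} and the density of $\cZ$ in $L^2$ give $V\equiv0$. So we suppose that $M(u)>0$ and derive a contradiction.

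\smallskip
{\bf Step 1: a uniform sign.} Mass and energy are conserved, translation invariant and continuous on $\cH$. Hence every $(f,g)\in\cK$ satisfies $f\ne0$ and $E(f,g)\le\kappa^2/4$. By Lemma \ref{lem:var}, the continuous functions $\big|\|\re g\|_2-\kappa\big|$ and $\|f\|_4$ do not vanish on $\cK$. By compactness they have a positive lower bound there.

The function $t\mapsto\|n(t)\|_2-\kappa$ is continuous and never vanishes, so it has a constant sign $\sigma\in\{-1,+1\}$. Lemma \ref{lem:var} and \eqref{sob} now provide $c_0>0$ such that
\begin{equation}\label{sign}
-\sigma K^\sigma_v(u(t),V(t))\ge c_0\qquad\text{for all }t\in\R\text{ and }|v|\le1 .
\end{equation}

\smallskip
{\bf Step 2: the choice of the frame.} Let $v,t_m,R_m$ be given by Lemma \ref{lem:line}. By Theorem \ref{thm:speed}, $|v|=c_*\le1$. Fix $\delta>0$. For $m$ large, let $\cV_m$ be the functional \eqref{virial} with this $v$, with $\sigma$ from Step 1, and with
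\[
t_0=t_m,\qquad x_0=x(t_m),\qquad R=\delta R_m .
\]
By \eqref{line}, for $m$ large and $t\in[t_m,t_m+R_m]$,
\[
|x(t)-x_0-(t-t_0)v|\le\tfrac12\delta R_m .
\]
For such $t$, the region $\{|y|\ge R\}$ is contained in $\{|x-x(t)|\ge\delta R_m/2\}$. By \eqref{tight}, the right-hand side of \eqref{Vder} tends to zero as $m\to\infty$, uniformly on this time interval.

\smallskip
{\bf Step 3: conclusion.} By \eqref{Vder} and \eqref{sign}, for $m$ large we have $-\sigma\cV_m'\ge c_0/2$ on $[t_m,t_m+R_m]$. Integrating and using \eqref{Vbound}, we obtain
\[
\frac{c_0}2R_m\le|\cV_m(t_m+R_m)|+|\cV_m(t_m)|\le C\delta R_m ,
\]
where $C$ does not depend on $\delta$ or $m$. This is impossible if $\delta<c_0/(2C)$. \qed

\begin{remark}
It is enough to assume in Theorem \ref{thm:rigid} that the orbit for $t\ge0$ is precompact modulo translations. Indeed, take a limit of $(u,V)(t,\cdot+x(t))$ along a sequence $t\to\infty$. By Proposition \ref{prop:lwp}, the solution with this datum stays in the translates of a compact set, so it is global and almost periodic. It has the same mass and energy as $(u,V)$. Both therefore vanish, which gives $u\equiv0$ and then $V\equiv0$.
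\end{remark}

\section{Subsonic motion}

It remains to prove Lemma \ref{lem:nowaste} and Theorem \ref{thm:speed}. We first show that a soliton-like solution does not radiate. We then pass to large scales, where its density becomes a point mass in uniform motion.

\subsection{Absence of radiation}

\begin{proof}[The proof of Lemma \ref{lem:nowaste}]
Fix $t\in\R$ and $g\in\cZ$, and let $G(s)=e^{i(s-t)|\nabla|}g$. Since $V_s=i|\nabla|V+i|\nabla|\rho$, we have
\begin{equation}\label{duh}
\frac d{ds}\langle V(s),G(s)\rangle=i\big\langle\rho(s),|\nabla|G(s)\big\rangle .
\end{equation}
By mass conservation and \eqref{disp}, the right-hand side is bounded by a constant times $M(u)(1+|s-t|)^{-3/2}$. It is therefore integrable on $\R$.

Next we split $\langle V(s),G(s)\rangle$ according to whether $|x-x(s)|\le C(\eta)$ or not. By \eqref{tight},
\[
|\langle V(s),G(s)\rangle|\lesssim C(\eta)^2\|G(s)\|_\infty+\eta^{1/2}\|g\|_2 .
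\]
Letting $s\to\pm\infty$ and then $\eta\to0$, we see from \eqref{disp} that $\langle V(s),G(s)\rangle\to0$ as $s\to\pm\infty$. Integrating \eqref{duh} over $(-\infty,t]$ and over $[t,\infty)$ gives \eqref{nowaste}.
\end{proof}

In the double Duhamel argument of \cite{KV,MZ}, the forward and backward formulas are paired with each other. That produces a double time integral, which the decay \eqref{disp} would not control. Here we only need to equate them.

\begin{proposition}\label{prop:norad}
Let $(u,V)$ be almost periodic modulo translations. Let $h\in\cZ$ and $H(s,\cdot)=e^{is|\nabla|}h$. Then, for all $t_0\in\R$, $x_0\in\R^4$ and $R>0$,
\begin{equation}\label{norad}
\int_\R\int_{\R^4}\rho(t_0+Rs,x)\,H\Big(s,\frac{x-x_0}R\Big)dx\,ds=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $h_R(x)=h((x-x_0)/R)$, which belongs to $\cZ$. Apply \eqref{nowaste} with $t=t_0$ and $g=|\nabla|^{-1}h_R$, and subtract the two expressions. Since $\rho$ is real, taking complex conjugates gives
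\[
\int_\R\int_{\R^4}\rho(t,x)\,\big(e^{i(t-t_0)|\nabla|}h_R\big)(x)\,dx\,dt=0 .
\]
Finally,
\[
\big(e^{i(t-t_0)|\nabla|}h_R\big)(x)=H\Big(\frac{t-t_0}R,\frac{x-x_0}R\Big),
\]
and we substitute $t=t_0+Rs$.
\end{proof}

\subsection{Cherenkov radiation}

\begin{lemma}\label{lem:cher}
Let $v\in\R^4$ with $|v|>1$. There is $h\in\cZ$ such that $H(s,\cdot)=e^{is|\nabla|}h$ satisfies
\[
\int_\R H(s,sv)\,ds>0 .
\]
\end{lemma}

\begin{proof}
Let $\Phi(\xi)=|\xi|+v\cdot\xi$. On $\R^4\setminus\{0\}$ this function is smooth, and $|\nabla\Phi|\ge|v|-1>0$. Since $\Phi(v)>0>\Phi(-v)$ and the sphere $\{|\xi|=|v|\}$ is connected, there is $\xi_0\ne0$ with $\Phi(\xi_0)=0$. Choose $h\in\cZ$ with $\hat h\ge0$ and $\hat h(\xi_0)>0$. By the coarea formula,
\[
H(s,sv)=\frac1{(2\pi)^2}\int_{\R^4}e^{is\Phi(\xi)}\hat h(\xi)\,d\xi=\frac1{(2\pi)^2}\int_\R e^{is\tau}F(\tau)\,d\tau,
\]
where
\[
F(\tau)=\int_{\{\Phi=\tau\}}\frac{\hat h}{|\nabla\Phi|}\,dS .
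\]
As $\Phi$ is a submersion near the support of $\hat h$, we have $F\in C_c^\infty(\R)$. By the choice of $h$, $F(0)>0$. Fourier inversion gives $\int_\R H(s,sv)\,ds=F(0)/(2\pi)>0$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:speed}]
Let $M=M(u)>0$, and let $v,t_m,R_m,X_m$ be as in Lemma \ref{lem:line}, so that $|v|=c_*$. For $h\in\cZ$ and $H(s,\cdot)=e^{is|\nabla|}h$, put
\[
I_m(s):=\int_{\R^4}\rho(t_m+R_ms,x)\,H\Big(s,\frac{x-x(t_m)}{R_m}\Big)dx .
\]
By Proposition \ref{prop:norad}, $\int_\R I_m(s)\,ds=0$ for every $m$. By mass conservation and \eqref{disp},
\begin{equation}\label{dom}
|I_m(s)|\le C_hM(1+|s|)^{-3/2},
\end{equation}
uniformly in $m$.

Fix $s$, and write
\[
\frac{x-x(t_m)}{R_m}=X_m(s)+\frac{x-x(t_m+R_ms)}{R_m} .
\]
Splitting the integral according to whether $|x-x(t_m+R_ms)|\le C(\eta)$ or not, we get from \eqref{tight}
\[
\big|I_m(s)-M\,H(s,X_m(s))\big|\le M\|\nabla H(s)\|_\infty\frac{C(\eta)}{R_m}+2\eta\|H(s)\|_\infty .
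\]
Let $m\to\infty$ and then $\eta\to0$. By \eqref{line}, $I_m(s)\to M\,H(s,sv)$. In view of \eqref{dom}, dominated convergence yields
\[
M\int_\R H(s,sv)\,ds=0\qquad\text{for every }h\in\cZ .
\]
By Lemma \ref{lem:cher}, this is possible only if $|v|\le1$.
\end{proof}

This completes the proof of Theorem \ref{thm:rigid}, and with it the proof of Theorem \ref{thm:main}.

\section{Appendix}

We prove Lemma \ref{lem:laws}. Suppose first that $(u,V)$ is a classical solution as in Definition \ref{def:sol}. The real and imaginary parts of the second equation in \eqref{zak} give
\begin{equation}\label{first}
n_t=-\dv w,\qquad\varphi_t=-(n+\rho),\qquad w_t=-\nabla(n+\rho).
\end{equation}

From $u_t=i(\Delta u-nu)$ we obtain \eqref{mass}, and also
\begin{align*}
\pa_tj_k&=\re\big(\bar u\,\pa_k\Delta u-\Delta\bar u\,\pa_ku\big)-\rho\,\pa_kn\\
&=-2\pa_l\re(\pa_k\bar u\,\pa_lu)+\tfrac12\pa_k\Delta\rho-\rho\,\pa_kn .
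\end{align*}
Since $w$ is a gradient, $w_l\pa_lw_k=\frac12\pa_k|w|^2$. Hence \eqref{first} gives
\begin{align*}
\pa_t(nw_k)&=-w_k\pa_lw_l-n\,\pa_k(n+\rho)\\
&=-\pa_l(w_kw_l)+\tfrac12\pa_k\big(|w|^2-n^2\big)-n\,\pa_k\rho .
\end{align*}
When we add these two identities, the last terms combine to $-\pa_k(n\rho)$, and \eqref{mom} follows. Likewise
\[
\pa_t(n\varphi)=-\varphi\dv w-n(n+\rho)=-\dv(\varphi w)+|w|^2-n^2-n\rho,
\]
which is \eqref{equi}.

For a general solution we pass to the limit in Definition \ref{def:sol}. The quantities $\rho$, $j$, $nw$, $S_{kl}$, $|w|^2$, $n^2$ and $n\rho$ are continuous maps from $\cH$ to $L^1$. By \eqref{phi}, $n\varphi$ and $\varphi w$ are continuous maps from $\cH$ to $L^{4/3}$. Therefore \eqref{mass}--\eqref{equi} persist in the sense of distributions. \qed

\end{document}
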